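\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\PP{\mathcal{P}}
\def\YY{\mathcal{Y}}
\def\ZZ{\mathcal{Z}}
\def\dd{\mathfrak{d}}
\def\ur{\operatorname{ur}}
\def\ord{\operatorname{ord}}
\def\Br{\operatorname{Br}}
\def\cor{\operatorname{cor}}

\begin{document}

\title{Threefolds with prescribed degree of unirationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The degree of unirationality of a unirational variety is the least degree of a dominant rational map to it from a projective space of the same dimension.
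We show that every positive even integer is the degree of unirationality of a smooth complex projective threefold.
In particular, this invariant is unbounded among unirational threefolds.
\end{abstract}

\maketitle

\section{Introduction}

For a unirational complex variety $X$ of dimension $n$, let $\ur(X)$ be the least degree of a dominant rational map $\P^n\dashrightarrow X$.
By the theorems of L\"uroth and Castelnuovo, $\ur(X)=1$ if $n\leq2$.
Threefolds with $\ur(X)>1$ were found in \cite{AM,CG,IM}, and large values are known to occur in large dimension, through lower bounds for the torsion order \cite{CL,Sch}.
To our knowledge, it has been an open problem whether $\ur(X)$ is bounded when $X$ ranges over the unirational varieties of a fixed dimension.

We show that it is unbounded already for threefolds, by computing it exactly for a family of conic bundles.

\begin{Thm}\label{thm:main}
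For every even integer $d\geq2$, there exists a smooth projective unirational threefold $X$ over $\C$ with $\ur(X)=d$.
\end{Thm}

Our threefolds have torsion order at most $2$ (Example \ref{ex:torsion}), so the lower bound has to come from elsewhere.
The closest earlier result that we know is due to Diller, Ji, and Riedl \cite{DJR}: a standard conic bundle over $\P^2$ whose discriminant is very general of degree at least $18$ has no rational multisection of degree two.
Those conic bundles are not known to be unirational.
Unirational conic bundles with discriminant of arbitrarily large degree were constructed in \cite{MM}.
For Theorem \ref{thm:main} we need unirational examples, and we need to control all maps from $\P^3$, including those which do not come from a multisection of small degree.

The proof has two steps.
Let $X\to\P^2$ be a conic bundle, and consider the Stein factorization $\P^3\dashrightarrow Y\to\P^2$ associated to a parametrization of bounded degree.
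The first step, Proposition \ref{prop:irreducible}, concerns the cover $Y$: a very general plane curve of large degree stays irreducible in \emph{every} cover of bounded degree whose canonical class is not too positive.
These covers do not form a bounded family, and they are allowed to depend on the curve.
The second step, Proposition \ref{prop:bound}, concerns the fibers of $\P^3\dashrightarrow Y$: if the residue of the conic along a curve $\Delta$ survives on $Y$, then $\deg\Delta$ is bounded in terms of the multiplicities of $\Delta$ and the degree of the parametrization.
We then build conic bundles whose residue is killed by a chosen rational cover of degree $d$, and by no rational cover of smaller degree.

Both steps rest on the Hodge Index Theorem.
Its use on fiber products of covers of the plane goes back to Kulikov's work on Chisini's problem \cite{Kul}; for related connectedness results, see \cite{Nori}.
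Its application to a section and the relative canonical class of a fibered surface is classical \cite{Szp,Zhang}.
The first step also uses a theorem of Xi Chen \cite{Chen}.
For birational maps, the second step is a weak form of Sarkisov's theorem \cite{Sar}.

In Section \ref{sec:application} we deduce a more precise statement when $d$ is a power of two.
We do not treat odd $d$, and we do not decide whether all rationally connected threefolds are unirational.
For background on conic bundles and on measures of irrationality, see the surveys \cite{Pro,CM}.

\subsection*{Notation}

We work over $\C$.
We write $h$ for the class of a line in $\P^2$ and for its pull-backs.
A \emph{cover} is a finite surjective morphism $\varphi\colon Y\to\P^2$ with $Y$ normal and integral.
The geometric genus of an integral curve $C$ is $g(C)$.

We use the Hodge Index Theorem in the following form.
If $U$ and $V$ are $\mathbb{Q}$-Cartier divisors of fiber degree zero on a normal projective surface fibered over a curve, then
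\begin{equation}\label{eq:hodge}
U^2\leq0,\qquad V^2\leq0,\qquad (U\cdot V)^2\leq U^2\,V^2.
\end{equation}

\section{The irreducibility argument}\label{sec:irreducible}

\subsection{Small covers}

\begin{Def}
Let $a\geq1$.
A cover $Y\to\P^2$ is \emph{$a$-small} if $K_{Y^\circ}-ah$ is not big, where $Y^\circ$ is the minimal resolution of $Y$.
\end{Def}

Any other resolution gives the same notion.
By the ramification formula, an intermediate cover of an $a$-small cover is $a$-small.
The goal of this section is the following result.

\begin{Prop}\label{prop:irreducible}
For all $\delta,a\geq1$ there exists $m_0$ with the following property.
If $D\subset\P^2$ is a very general curve of degree $m\geq m_0$, then $\varphi^{-1}(D)$ is irreducible for every $a$-small cover $\varphi\colon Y\to\P^2$ of degree at most $\delta$.
\end{Prop}

Apart from smoothness, the only property of $D$ that we need is the next one.

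\begin{Thm}[{\cite[Theorem 1.7]{Chen}}]\label{thm:chen}
Let $D\subset\P^2$ be a very general curve of degree $m$.
For every integral curve $B'\neq D$, we have
\[
2g(B')-2+i(B',D)\geq(m-4)\deg B',
\]
where $i(B',D)$ is the number of points of the normalization of $B'$ lying over $D$.
\end{Thm}

Equivalently, if $\beta$ runs over the local branches of $B'$ at points of $D$, and $I_\beta$ is the intersection multiplicity of $\beta$ with $D$, then
\begin{equation}\label{eq:chen}
\sum_\beta(I_\beta-1)\leq 2g(B')-2+4\deg B'.
\end{equation}

For the rest of the section we fix $D$, and an $a$-small cover $\varphi\colon Y\to\P^2$ of degree $\delta\geq2$.
Let $B$ be its reduced branch curve and $b:=\deg B\geq1$.
All implied constants, and the meaning of ``$m$ large'', depend only on $\delta$ and $a$.
Let $P\sim K_{Y^\circ}+3h$ be the ramification divisor of $Y^\circ\to\P^2$.

\begin{Lem}\label{lem:linear}
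The divisor $P$ is nef, $(P+h)^2=O(b)$, and the sum of the geometric genera of the components of $B$ is $O(b)$.
\end{Lem}

\begin{proof}
Since $Y^\circ$ is the minimal resolution, $h$ is positive on every $K_{Y^\circ}$-negative extremal ray.
Such a ray has length at most $3$, and so $P$ is nef.
As $P-(a+3)h$ is not big, Siu's criterion \cite[Theorem 2.2.15]{Laz} gives $P^2\leq2(a+3)P\cdot h$.
Moreover, $P\cdot h\leq\delta b$ and $h^2=\delta$.
Hence $(P+h)^2=O(b)$.

For each component $B'$ of $B$, choose a component $R$ of $P$ dominating it.
We have $R^2\leq P\cdot R$: this follows from effectivity of $P$ if $R^2>0$, and from nefness otherwise.
Thus
\[
2g(B')-2\leq K_{Y^\circ}\cdot R+R^2\leq2P\cdot R.
\]
The right-hand sides add up to at most $2P^2$, and $B$ has at most $b$ components.
\end{proof}

Let $B_0$ be the union of the components of $B$ other than $D$.
If $D\subset B$, Lemma \ref{lem:linear} gives $(m-1)(m-2)=O(b)$.
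So, for $m$ large, we have in all cases
\begin{equation}\label{eq:B0}
\deg B_0\geq b/2.
\end{equation}
By \eqref{eq:chen} and Lemma \ref{lem:linear}, the branches $\beta$ of $B_0$ satisfy
\begin{equation}\label{eq:tangencies}
\sum_{I_\beta\geq2}I_\beta\leq2\sum_\beta(I_\beta-1)=O(b).
\end{equation}

\subsection{Semistable models}

The singularities of $B$ are arbitrary.
To deal with them, we view $Y$ as a family of covers of lines and use semistable reduction.

Let $Z\to\P^2$ be the Galois closure, with group $G$, and write $Y=Z/H$.
Choose a general point $o\in\P^2$.
Then $o\notin B\cup D$, and the preimage in $Z$ of a general line through $o$ is irreducible.
Also, for each $q\in D\cap B_0$, the line $\overline{oq}$ is tangent to no branch of $B\cup D$ at $q$.

Let $T\to\P^1$ be a finite morphism from a smooth connected curve, and let $\PP_0\to T$ be the pull-back of the ruling $\mathrm{Bl}_o\P^2\to\P^1$.
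We will enlarge $T$ several times.
\emph{All intersection numbers and volumes on surfaces over $T$, and all sums over points of $T$, are divided by $\deg(T/\P^1)$.}

We may assume that the preimages of $B$ and $D$ in $\PP_0$ are unions of sections.
We denote the $b$ sections over $B$ by $\sigma$, and the $m$ sections over $D$ by $\tau$.
If $D\subset B$, each $\tau$ is one of the $\sigma$.
All these sections are numerically equivalent to $h$, and $h^2=1$.
If $F$ is the pull-back of a point of $\P^1$, then $K_{\PP_0/T}\equiv F-2h$ and $F\cdot h=1$.

Starting from $\PP_0$, blow up the points at which some $\sigma$ meets another of these sections, and repeat until there are none left.
Then contract the $(-2)$-curves in the fibers which meet none of the sections.
We call the resulting surface $\PP$.
When $T$ is enlarged, we replace $\PP$ by its pull-back.

Let $\ZZ$ be the normalization of $\PP$ in the compositum of $\C(Z)$ and $\C(T)$.
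After enlarging $T$, both $\ZZ$ and $\ZZ/H$ are families of admissible covers of $\PP$, with branch sections $\sigma$ (see \cite[Section 4]{HM} and \cite{ACV}).
In particular, their fibers are reduced and nodal.
We may also assume that all their horizontal curves over $B\cup D$ are sections.

We denote by $\rho$ the ramification sections of $\ZZ/H\to\PP$, and by $\ell_\rho\geq2$ their ramification indices.
They are disjoint and lie in the smooth locus of the family, and there are at most $\delta b$ of them.
Let $\YY\to\PP_0$ be the stabilization of the family of maps $\ZZ/H\to\PP_0$, with the $\rho$ as marked points \cite{FP}.
The group $G$ acts on the set of \emph{sheets} $G/H=\{1,\dots,\delta\}$, and we have morphisms
\[
p_1,\dots,p_\delta\colon\ZZ\to\YY,\qquad p_{gi}=p_i\circ g^{-1}.
\]

Consider a section $\rho\subset\YY$ over $\sigma$, and a point $t_0\in T$.
Take analytic coordinates $(t,u)$ at $\rho(t_0)\in\YY$ and $(t,y)$ at $\sigma(t_0)\in\PP_0$, such that $\rho=\{u=0\}$ and $\sigma=\{y=0\}$.
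No other ramification section passes through $\rho(t_0)$.
Hence $\partial y/\partial u$ is a unit times $t^\lambda u^{\ell_\rho-1}$, for some integer $\lambda=\lambda(\rho,t_0)\geq0$.
After integrating and changing $u$, the map $\YY\to\PP_0$ is given by
\begin{equation}\label{eq:local}
y=t^{\lambda}u^{\ell_\rho}.
\end{equation}

\begin{Lem}\label{lem:rho}
On $\YY$, we have $\sum_\rho|\rho^2|=O(b)$ and $\sum_{\rho,t_0}\lambda(\rho,t_0)=O(b)$.
\end{Lem}

\begin{proof}
Let $\YY'$ be the minimal resolution of the stabilization of $\ZZ/H\to\PP_0$ \emph{without} marked points.
The ramification formula reads
\[
A:=K_{\YY'/T}+2h\equiv F+\sum_\rho(\ell_\rho-1)\rho+V,
\]
with $V$ effective and vertical.
Set $\psi_\rho:=K_{\YY'/T}\cdot\rho=-\rho^2$.
Intersecting with $\rho$, we get
\begin{equation}\label{eq:psi}
\ell_\rho\psi_\rho+1=\sum_{\rho'\neq\rho}(\ell_{\rho'}-1)\,\rho\cdot\rho'+V\cdot\rho\geq0.
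\end{equation}
So $A\cdot\rho=\psi_\rho+2>0$.
On a vertical curve, $K_{\YY'/T}$ has degree at least $-2$, and by stability it has non-negative degree if $h$ has degree zero.
Therefore $A$ is nef, and $\sum_\rho(\psi_\rho+2)\leq A^2$.

Let $\widehat Y$ be the blow-up of $Y^\circ$ at the points over $o$, and let $\widehat Y_T$ be the normalization of $\widehat Y\times_{\P^1}T$.
Since $\YY'$ is smooth, sections of $kA$ give sections of $k(K_{\widehat Y_T/T}+2h)$.
The divisor $K_{\widehat Y_T/T}$ is at most the pull-back of $K_{\widehat Y/\P^1}$.
Finally, $K_{\widehat Y/\P^1}+2h$ is linearly equivalent to $P+h$ minus the exceptional curves over $o$.
Comparing volumes, we find
\[
A^2\leq(P+h)^2=O(b).
\]

Now blow up $\YY'$ until the sections $\rho$ are disjoint.
This lowers $\rho^2$ by at most $\sum_{\rho'\neq\rho}\rho\cdot\rho'$.
By uniqueness of stable reduction, the resulting surface contracts to $\YY$, and the contraction does not lower $\rho^2$.
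So \eqref{eq:psi} shows that, on $\YY$,
\[
-\rho^2\leq(\ell_\rho+1)\psi_\rho+1\leq(\delta+1)(\psi_\rho+2).
\]
The analogue of \eqref{eq:psi} on $\YY$ is $1-\ell_\rho\rho^2=\sum_{t_0}\lambda(\rho,t_0)\geq0$.
Both estimates follow.
\end{proof}

\subsection{Counting intersections}

\begin{proof}[Proof of Proposition \ref{prop:irreducible}]
We use induction on $\delta$, the case $\delta=1$ being trivial.
From now on we only consider sections $\rho$ lying over $B_0$, and we let $R\subset\YY$ be their sum.

\begin{Claim}\label{claim:theta}
There are effective Cartier divisors $\Theta_c$ on $\ZZ$, indexed by the sets $c$ of at least two sheets, such that:
\begin{itemize}
\item $g\Theta_c=\Theta_{gc}$, for all $g\in G$;
\item $p_i^*R=\sum_{c\ni i}\Theta_c$, and the summands have disjoint supports;
\item $p_i=p_j$ on the support of $\Theta_c$, for all $i,j\in c$;
\item $\Theta_c^2\geq-O(b)$.
\end{itemize}
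\end{Claim}

\begin{proof}[Proof of Claim \ref{claim:theta}]
Let $z\in\ZZ$ be a point with $p_i(z)\in\rho$.
By \eqref{eq:local}, the rotations $u\mapsto\zeta u$, with $\zeta^{\ell_\rho}=1$, are local automorphisms of $\YY$ over $\PP_0$.
Composing them with $p_i$ gives $\ell_\rho$ distinct local lifts of $\ZZ\to\PP_0$.
The germ $(\ZZ,z)$ is irreducible, so each of these lifts equals one of the $p_j$ near $z$.

Let $c(z,i)$ be the set of these $j$.
It is locally constant as $z$ moves in $p_i^{-1}(R)$.
For $j\in c(z,i)$ we have $p_j(z)=p_i(z)$ and $c(z,j)=c(z,i)$, and $p_j^*R=p_i^*R$ near $z$.
We define $\Theta_c$ as the part of $p_i^*R$ on which $c(z,i)=c$.
This does not depend on $i\in c$, and the first three properties follow.

Finally, $\Theta_c^2=\Theta_c\cdot p_i^*R=(p_{i*}\Theta_c)\cdot R$.
Since $0\leq p_{i*}\Theta_c\leq|G|R$ and the $\rho$ are disjoint, the last property follows from Lemma \ref{lem:rho}.
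\end{proof}

Let $\dd$ run over the irreducible components of the preimage of $D$ in $Z$.
They are permuted transitively by $G$.
The orbits of the stabilizer $G_\dd$ on the sheets correspond to the components of $\varphi^{-1}(D)$, so we have to show that $G_\dd$ is transitive.
Let $D_\dd$ be the sum of the sections of $\ZZ\to T$ lying over $\dd$.

\begin{Claim}\label{claim:D}
The divisors $D_\dd$ are pairwise disjoint, and $D_\dd^2\geq-O(mb)$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{claim:D}]
Near a point of $\PP$ lying on exactly one $\tau$, the map $\ZZ\to\PP$ is branched at most along $\tau$.
So the sections over $\tau$ are disjoint there.
Two sections $\tau$ can meet in $\PP$ only if $D\not\subset B$, and only over a point of $D\setminus B$.
Over such a point $Z$ is \'etale and the curves $\dd$ are disjoint.
This proves the first assertion.

By symmetry, $D_\dd^2$ is then a positive multiple of $(\sum\tau)^2$, computed on $\PP$, with a factor at most $|G|$.
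Each blow-up which lowers $\tau^2$ lowers $\sum_{\sigma\neq\tau}\sigma\cdot\tau$ by at least as much.
Hence $\tau^2\geq1-b$ on $\PP$, and $(\sum\tau)^2\geq-mb$.
\end{proof}

Set $w(\dd,c):=D_\dd\cdot\Theta_c\geq0$.

\begin{Claim}\label{claim:count}
For $m$ large, the following hold.
\begin{enumerate}
\item[(a)] $\sum_\dd\sum_{c\ni1}w(\dd,c)\geq mb/2-O(b)$.
\item[(b)] If $c$ is not contained in a $G_\dd$-orbit, then $w(\dd,c)=O(b)$.
\end{enumerate}
\end{Claim}

\begin{proof}[Proof of Claim \ref{claim:count}]
Let $\rho$ lie over $\sigma$, and suppose that $\sigma(t_0)\in\PP_0$ lies over a point $q\in D\cap B_0$.
By the choice of $o$, exactly one $\tau$ passes through $\sigma(t_0)$.
Let $\kappa$ be its order of contact with $\sigma$.
For fixed $\sigma$, the sum of the numbers $\kappa$ over $t_0$ is $m$.

By \eqref{eq:local}, the horizontal part of the preimage of $\tau$ in $\YY$ meets $\rho$ at $\rho(t_0)$ with multiplicity $\max(\kappa-\lambda,0)$, and it is reduced there.
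By the projection formula, the contribution of $(\rho,t_0)$ to $(\sum_\dd D_\dd)\cdot p_i^*R$ lies between $\max(\kappa-\lambda,0)$ and $|G|\max(\kappa-\lambda,0)$.
Together with \eqref{eq:B0} and Lemma \ref{lem:rho}, this gives (a).

For (b), let $z\in D_\dd\cap\Theta_c$ and $i\in c$, and write $p_i(z)=\rho(t_0)$.
Then $\lambda<\kappa$.
Let $\beta$ be the branch of $B_0$ at $q$ determined by $(\sigma,t_0)$.
We will show that $I_\beta\geq2$.
This is enough, by \eqref{eq:tangencies}: the numbers $\kappa$ belonging to $\beta$ add up to $I_\beta$, and at most $\delta$ sections $\rho$ lie over each $\sigma$.

Suppose that $I_\beta=1$.
Then $\kappa$ equals the ramification index $\varepsilon$ of $T\to\P^1$ at $t_0$.
All branches of $B\cup D$ at $q$ are transverse to $\overline{oq}$, so any two of our sections through $\sigma(t_0)$ have contact at least $\varepsilon$.
By the construction of $\PP$, the function $y$ therefore vanishes to order at least $\varepsilon$ on each exceptional curve of $\PP$ over $\sigma(t_0)$.
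The fiber component of $\YY$ through $\rho(t_0)$ comes from a fiber component of $\ZZ/H$, which is finite over $\PP$.
Hence $\lambda=0$ or $\lambda\geq\varepsilon$.
Since $\lambda<\kappa=\varepsilon$, we get $\lambda=0$.

The surface $Y\times_{\P^2}\PP_0$ is normal, being flat over $T$ with reduced fibers and smooth general fiber.
As $\lambda=0$, the birational morphism from $\YY$ to it is quasi-finite at $\rho(t_0)$, and so it is a local isomorphism there.
Thus, near the image $q'\in Y$ of $\rho(t_0)$, the cover $\varphi$ is branched only along $\beta$.
This branch is smooth and transverse to $D$, so $\varphi$ is locally cyclic and $\varphi^{-1}(D)$ is smooth at $q'$.
But by Claim \ref{claim:theta}, the components of $\varphi^{-1}(D)$ corresponding to the sheets $j\in c$ all pass through $q'$.
They must coincide, contrary to the assumption on $c$.
\end{proof}

By Claim \ref{claim:count}(a), there is a set $c$ such that the average $\overline w$ of $w(\dd,c)$ over all $\dd$ satisfies
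\[
\overline w\geq\gamma\,mb,
\]
where $\gamma>0$ depends only on $\delta$.
Each translate of $c$ under $G$ has the same average.

Let $c'\neq c''$ be two translates of $c$ with a common sheet.
The divisors $\Theta_{c'}-\Theta_{c''}$ and $D_\dd-D_{\dd'}$ have fiber degree zero, and by Claims \ref{claim:theta} and \ref{claim:D},
\[
(\Theta_{c'}-\Theta_{c''})^2\geq-O(b),\qquad (D_\dd-D_{\dd'})^2\geq-O(mb).
\]
We apply \eqref{eq:hodge} and average over $\dd'$, to obtain
\begin{equation}\label{eq:close}
w(\dd,c')-w(\dd,c'')=O(b\sqrt m).
\end{equation}

Consider the equivalence relation on the sheets generated by membership in a common translate of $c$.
Its classes form a system of blocks for $G$, and they define an intermediate cover of degree less than $\delta$.
This cover is $a$-small, so by induction $G_\dd$ is transitive on the blocks.

The function $w(\dd,\cdot)$ is $G_\dd$-invariant.
Hence \eqref{eq:close} holds for \emph{any} two translates of $c$.
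For fixed $\dd$, the average of $w(\dd,c')$ over the translates $c'$ is again $\overline w$, and so
\[
w(\dd,c')\geq\gamma\,mb-O(b\sqrt m)
\]
for all of them.
If $m$ is large, Claim \ref{claim:count}(b) shows that each translate lies in one $G_\dd$-orbit.
Then each block lies in one orbit, and $G_\dd$ is transitive on the sheets.
\end{proof}

\section{The case of conic bundles}\label{sec:conic}

Let $K:=\C(\P^2)$.
By de Jong's theorem \cite{dJ}, period and index agree in $\Br(K)$.
So every $\alpha\in\Br(K)[2]$ is the class of a conic over $K$.
We denote by $X_\alpha\to\P^2$ a smooth projective threefold with this conic as generic fiber.

For a dominant rational map $\theta\colon\P^3\dashrightarrow X_\alpha$, let $K_\theta$ be the algebraic closure of $K$ in $\C(\P^3)$.
It is the function field of a unirational surface.
Since the conic is geometrically integral, $[K_\theta:K]$ divides $\deg\theta$.

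\subsection{A bound for the discriminant}

\begin{Prop}\label{prop:bound}
Let $\Delta\subset\P^2$ be an integral curve whose points have multiplicity at most $\mu$.
Let $\theta\colon\P^3\dashrightarrow X_\alpha$ be dominant, and let $Y$ be the normalization of $\P^2$ in $K_\theta$.
Assume that the image of $\alpha$ in $\Br(K_\theta)$ has non-zero residue along every prime divisor of $Y$ which dominates $\Delta$ with ramification index one.
Then
\[
\deg\Delta\leq6\mu+648\deg\theta.
\]
\end{Prop}

\begin{proof}
We first arrange that the fibers of $\P^3\dashrightarrow Y$ have genus at least two.
Compose $\theta$ with the map $(x_0:\dots:x_3)\mapsto(x_0^3:\dots:x_3^3)$, in general coordinates.
The four coordinate planes meet the closure of a general fiber transversely, at distinct smooth points.
The induced $(\Z/3)^3$-cover of this fiber is connected, because the inertia groups generate.
Its genus $g$ satisfies $2g-2\geq27(-2+\frac83)>0$.
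So $Y$ does not change, and $g\geq2$.
The general fiber now maps to the corresponding conic with degree
\[
k\leq27\deg\theta.
\]

Let $M\to\P^3$ be a resolution of the composite map, and let $f\colon M\to\P^2$ be the induced morphism.
Let $C\subset\P^3$ be a general line, which we also view in $M$, and set $e:=f^*h\cdot C>0$.
Call a prime divisor $E\subset\P^3$ \emph{good} if it dominates $\Delta$ and $\ord_E(f^*\Delta)=1$.
Let $t_1,\dots,t_r$ be the points at which $C$ meets good divisors.
We claim that
\begin{equation}\label{eq:r}
r\geq(\deg\Delta-6\mu)\,e.
\end{equation}

Let $Q$ be the divisorial zero locus of $f^*\Omega^2_{\P^2}\to\Omega^2_M$.
The bundle $\Omega^2_{\P^3}|_C$ is a sum of negative line bundles, so $Q\cdot C\leq3e$.
Suppose that $E$ appears in $f^*\Delta$ and is not good.
The restriction of $\ord_E$ to $K$ is $j\ord_{E'}$, for some $j\geq1$ and some prime divisor $E'$ on a smooth model of $\P^2$.
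Let $a(E')$ be the log discrepancy of $E'$ over $\P^2$.
Then $j\,a(E')\geq2$, because either $j\geq2$ or $E'$ is exceptional.
A computation in local coordinates gives $\ord_EQ\geq j\,a(E')-1$.

Since $\Delta$ has multiplicities at most $\mu$, the pair $(\P^2,\Delta/\mu)$ is log canonical \cite[Proposition 9.5.13]{Laz}.
Therefore
\[
\ord_E(f^*\Delta)\leq\mu\,j\,a(E')\leq2\mu\ord_EQ.
\]
These divisors contribute at most $6\mu e$ to $f^*\Delta\cdot C=e\deg\Delta$, which proves \eqref{eq:r}.

Next, consider $M\times_{\P^2}C$.
It has dimension two, so it is a local complete intersection.
Its dualizing sheaf relative to $C$ is the pull-back of $\OO(K_M-f^*K_{\P^2})$, which has degree $3e-4$ on the diagonal section $x$.
Let $\Sigma\to C$ be the relatively minimal model of the component containing $x$, and set $\omega:=K_{\Sigma/C}$.

Normalizing that component and taking its minimal resolution subtracts from the canonical class an effective divisor not containing $x$.
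Contracting vertical $(-1)$-curves does not increase the canonical degree of $x$.
Thus $\omega\cdot x\leq3e$.
By Arakelov's theorem \cite{Ara}, $\omega$ is nef.
The divisor $\Xi:=x-\frac{\omega}{2g-2}$ has fiber degree zero, and $x^2=-\omega\cdot x$.
Hence
\begin{equation}\label{eq:xi}
-\Xi^2=\frac g{g-1}\,\omega\cdot x-\frac{\omega^2}{(2g-2)^2}\leq6e.
\end{equation}

The hypothesis on the residues enters through the following claim, which we prove below.

\begin{Claim}\label{claim:W}
For each $i$, there is a divisor $W_i$ on $\Sigma$, supported in the fiber over $t_i$, such that
\[
x\cdot W_i=1,\qquad\omega\cdot W_i=0,\qquad W_i^2\geq-4k.
\]
\end{Claim}

The divisor $W:=\sum_iW_i$ then satisfies $\Xi\cdot W=r$ and $W^2\geq-4kr$.
By \eqref{eq:hodge} and \eqref{eq:xi}, we have $r^2\leq24ker$.
Together with \eqref{eq:r}, this gives $\deg\Delta\leq6\mu+24k$, as required.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:W}]
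The good divisor through $t_i$ dominates a prime divisor $\Gamma\subset Y$ which is unramified over $\Delta$.
Moreover, $C\to Y$ meets $\Gamma$ transversely at $t_i$, in a general point of $\Gamma$.
Since the residue along $\Gamma$ is non-zero, the conic has an equation
\[
z_0^2-\eta z_1^2=\pi z_2^2
\]
over $\OO_{Y,\Gamma}$, where $\pi$ is a uniformizer and $\eta$ is a unit whose image $\overline\eta\in\C(\Gamma)$ is not a square.
Over a small disc around $t_i$, this equation defines a smooth surface.
Its special fiber is the union of two $(-1)$-curves $\Lambda$ and $\Lambda'$, corresponding to the two square roots of $\overline\eta$.

Over the disc, $\Sigma$ has a rational map of degree $k$ to this surface.
Resolve the map, pull back $\Lambda-\Lambda'$, and push forward to $\Sigma$.
We obtain
\[
W_i=\sum_\Phi\bigl(\ord_\Phi\Lambda-\ord_\Phi\Lambda'\bigr)\,\Phi,
\]
where $\Phi$ runs over the components of the fiber over $t_i$.
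Pushing forward does not lower the self-intersection, so $W_i^2\geq k(\Lambda-\Lambda')^2=-4k$.

The section $x$ meets a single component $\Phi$, which has multiplicity one.
For this component, $\ord_\Phi\Lambda$ and $\ord_\Phi\Lambda'$ are non-negative integers with sum $1$.
Exchanging $\Lambda$ and $\Lambda'$ if necessary, we get $x\cdot W_i=1$.

It remains to compute $\omega\cdot W_i$.
Take the minimal regular model over $\OO_{Y,\Gamma}$ of the generic fiber of $M\to Y$, and spread it out over an open subset of $Y$.
By generic smoothness, its restriction to a curve germ transverse to $\Gamma$ at a general point is a smooth surface, whose canonical class is relatively nef.
So this model restricts to $\Sigma$ near $t_i$.
The components $\Phi$, their canonical degrees, and the coefficients of $W_i$ are therefore those of the special fiber over an algebraic closure of $\C(\Gamma)$.

The absolute Galois group of $\C(\Gamma)$ permutes these components and preserves their canonical degrees.
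Since $\overline\eta$ is not a square, some element exchanges $\Lambda$ and $\Lambda'$, and so sends $W_i$ to $-W_i$.
Hence $\omega\cdot W_i=0$.
\end{proof}

\subsection{The construction}

We now combine Propositions \ref{prop:irreducible} and \ref{prop:bound}.
We will use that corestriction is compatible with base change and with residues \cite[Section 1]{Rost}.

\begin{Prop}\label{prop:construction}
Let $L/K$ be a finite field extension, let $\chi\in L^*$ be a non-square, and let $N\geq1$.
Then there exists $\alpha\in\Br(K)[2]$ with the following properties.
\begin{enumerate}
\item[(a)] If $K'/K$ is a finite extension and $\chi$ is a square in $L\otimes_KK'$, then $K'$ splits $\alpha$.
\item[(b)] If $\theta\colon\P^3\dashrightarrow X_\alpha$ is dominant of degree at most $N$, then $\chi$ is a square in at least one field factor of $L\otimes_KK_\theta$.
\end{enumerate}
\end{Prop}

\begin{proof}
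Let $p\colon S\to\P^2$ be the normalization in $L$, and set $\mu:=[L:K]$.
Using a general linear projection, choose a second finite morphism $\nu\colon S\to\P^2$ which is injective on a general fiber of $p$.
Choose a curve $B_*\subset\P^2$ outside of which $p$ is \'etale and $\chi$ is a unit.
Fix $a\geq1$ such that $a\nu^*h-p^*B_*$ is linearly equivalent to an effective divisor.

Let $m_0$ be given by Proposition \ref{prop:irreducible} for $a$ and $\delta=2N\deg\nu$.
Choose $m\geq m_0$ with $m>6\mu+648N$, and a very general plane curve $D$ of degree $m$.
Let $\xi\in L^*$ be the pull-back under $\nu$ of an equation for $D$ in a fixed affine chart.
We define
\[
\alpha:=\cor_{L/K}(\chi,\xi),
\]
where $(\chi,\xi)\in\Br(L)[2]$ is the quaternion symbol.
Property (a) follows by base change.

Set $D':=\nu^{-1}(D)$ and $\Delta:=p(D')$.
By Bertini's theorem, $D'$ is smooth and irreducible.
We check that $D'\to\Delta$ is birational.
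The pairs $s\neq s'$ in $S$ with $p(s)=p(s')$ form a set of dimension at most two, and those with also $\nu(s)=\nu(s')$ form a subset of dimension at most one.
The requirement $s,s'\in D'$ imposes one condition on $D$ on this subset, and two conditions outside it.
So $D'$ contains only finitely many such pairs.

It follows that $\deg\Delta=m\,\nu^*h\cdot p^*h\geq m$.
The multiplicity of $\Delta$ at a point $q$ is the length of the fiber of $D'$ over $q$.
This is at most $\mu$, since $p$ is finite and flat of degree $\mu$.
As $D$ is general, $\Delta$ is contained neither in $B_*$ nor in the image of the poles of $\xi$.
So the residue of $\alpha$ along $\Delta$ is the square class of
\[
\chi|_{D'}\in\C(D')^*=\C(\Delta)^*.
\]

Suppose now that (b) fails for some $\theta$, and let $Y$ be the normalization of $\P^2$ in $K_\theta$.
Let $\Gamma\subset Y$ be a prime divisor which is unramified over $\Delta$.
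The map $p$ is \'etale over the generic point of $\Delta$, and $\C(D')=\C(\Delta)$.
So there are a factor $L'$ of $L\otimes_KK_\theta$, and a divisorial valuation $v$ of $L'$ lying over both $D'$ and $\Gamma$, whose residue field is $\C(\Gamma)$.
By assumption, $L'':=L'(\sqrt\chi)$ is a quadratic field extension of $L'$.

Through $\nu$, the field $L''$ defines a cover of $\P^2$ of degree at most $\delta$.
This cover is $a$-small.
Indeed, let $\varphi\colon Y^\circ\to\P^2$ be the morphism from a resolution of $Y$, and let $\pi\colon Y''\to Y^\circ$ be the normalization in $L''$.
The surface $Y''$ maps to $S$, and $\pi$ is \'etale outside $\varphi^{-1}(B_*)$.
Thus, up to linear equivalence,
\[
K_{Y''}-a\nu^*h\leq\pi^*(K_{Y^\circ}+\varphi^*B_*)-a\nu^*h\leq\pi^*K_{Y^\circ}.
\]
The last divisor is not big, because $Y^\circ$ is unirational.

By Proposition \ref{prop:irreducible}, only one valuation of $L''$ lies over $D$.
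In particular, $v$ does not split in $L''$, which means that $\chi|_{D'}$ is not a square in $\C(\Gamma)$.
So the residue of $\alpha$ along every such $\Gamma$ is non-zero.
Proposition \ref{prop:bound} now gives $m\leq\deg\Delta\leq6\mu+648N$, contradicting the choice of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $d=2n$ and $K=\C(s,t)$.
Let $K_*:=\C(s,u)$, where $u^d-u=t$.
The polynomial $u^d-u$ has simple critical points with distinct critical values, so the Galois closure of $K_*/K$ has group $\mathfrak S_d$.

Let $L/K$ correspond to the $\mathfrak S_d$-set of unordered partitions of $\{1,\dots,d\}$ into two halves with $n$ elements each.
Let $L(\sqrt\chi)$ correspond to the set of ordered ones.
We take $\alpha$ as in Proposition \ref{prop:construction}, with $N=d$, and set $X:=X_\alpha$.

A point of $\{1,\dots,d\}$ singles out one half of each partition.
Hence $\chi$ is a square in $L\otimes_KK_*$, and $K_*$ splits $\alpha$.
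The field $\C(X)\otimes_KK_*$ is then purely transcendental over $\C$, and it has degree $d$ over $\C(X)$.
So $X$ is unirational and $\ur(X)\leq d$.

Suppose that $\theta\colon\P^3\dashrightarrow X$ is dominant of degree less than $d$.
The image $U\subset\mathfrak S_d$ of the absolute Galois group of $K_\theta$ then has index less than $d$.
If $d=2$, then $U=\mathfrak S_2$.
If $d=4$, then $U$ contains the normal Klein four-group.
If $d\geq6$, then $U$ contains the alternating group.
In each case, the two halves of any partition are exchanged by an element of $U$.
This says that $\chi$ is a square in no factor of $L\otimes_KK_\theta$, which contradicts Proposition \ref{prop:construction}(b).
\end{proof}

\section{A refinement}\label{sec:application}

When $d$ is a power of two, a different choice of $L$ lets us describe all parametrizations up to any prescribed degree.

\begin{Cor}\label{cor:cyclic}
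For all $k,N\geq1$, there exist a smooth projective threefold $X$ and a dominant rational map $\theta_0\colon\P^3\dashrightarrow X$ of degree $2^k$, such that every dominant rational map $\P^3\dashrightarrow X$ of degree at most $N$ factors through $\theta_0$.
In particular, a positive integer at most $N$ is the degree of such a map if and only if it is divisible by $2^k$.
\end{Cor}

\begin{proof}
Set $K_*:=K(t^{1/2^k})$, $\chi:=t^{1/2^{k-1}}$, and $L:=K(\chi)$.
Let $X:=X_\alpha$ be given by Proposition \ref{prop:construction}.
The extension $K_*/K$ is cyclic, and $\chi$ is a square in $L\otimes_KK_*$.
As before, $\C(X)\otimes_KK_*$ is a rational function field, and this defines $\theta_0$.

Let $\theta$ have degree at most $N$, and let $U\subset\Z/2^k$ be the image of the absolute Galois group of $K_\theta$.
If $U$ were non-trivial, it would contain $\mathrm{Gal}(K_*/L)$, and $\chi$ would be a square in no factor of $L\otimes_KK_\theta$.
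So $U$ is trivial.
Thus $K_*$ embeds into $K_\theta$ over $K$, and $\theta$ factors through $\theta_0$.
Conversely, all multiples of $2^k$ occur, since $\P^3$ has rational self-maps of every degree.
\end{proof}

\begin{Ex}\label{ex:torsion}
The torsion order of $X$ is the least positive integer which kills the zero-cycles of degree zero, modulo rational equivalence, over every extension of $\C$.
It divides the degree of every parametrization \cite{CL}.

For $\pi\colon X_\alpha\to\P^2$, any zero-cycle $z$ can be moved into smooth fibers.
On a smooth conic, zero-cycles of the same degree are rationally equivalent.
Hence $2z=-K_{X_\alpha}\cdot\pi^*\pi_*z$, and this vanishes if $z$ has degree zero.
So the threefolds in Theorem \ref{thm:main} and Corollary \ref{cor:cyclic} have torsion order at most $2$.
We do not know whether, for those in Corollary \ref{cor:cyclic} with $N$ large, the degree of \emph{every} parametrization is divisible by $2^k$.
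\end{Ex}

\end{document}
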